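\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\mathbf e}
\newcommand{\g}{\mathfrak g}
\newcommand{\nplus}{\mathfrak n_+}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rad}{rad}
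\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\title[Hereditary Algebras and Positive Roots]
{Indecomposable Modules over Hereditary Algebras and Kac--Moody Positive Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over any field, the dimension vector of an indecomposable module over a finite-dimensional hereditary algebra is a positive root of the associated symmetrizable Kac--Moody algebra, and that a real root determines the module.
We show that every positive root occurs if the algebra is separable modulo its radical, and also for all species over global and local fields.
In particular, the dimension vectors of indecomposable modules are exactly the positive roots for every hereditary algebra over a perfect field.
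The proofs use reductions of lattices, coverings of valued graphs and deformed preprojective relations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finite-dimensional hereditary algebra determines a symmetrizable generalized Cartan matrix $C$, and hence the positive part $\nplus(C)$ of a Kac--Moody algebra. Over an algebraically closed field, $C$ is symmetric. In this case Kac \cite{Kac80,Kac83} proved that the dimension vectors of indecomposable modules are the roots of $\nplus(C)$, and that each real root belongs to only one indecomposable module.

Nonsymmetric matrices require other ground fields. Dlab and Ringel \cite{DR76} treated species of Dynkin and Euclidean type over any field; see also \cite{Rin76} for bimodules. Deng and Xiao \cite{DX03} and Hubery \cite{Hub04} extended Kac's theorem to all species over finite fields. For quivers, Schofield \cite{Sch92} showed that real root modules are defined over the prime field, and Crawley-Boevey \cite{CB01} treated indivisible roots in characteristic zero with deformed preprojective algebras. To our knowledge, the problem for general hereditary algebras has remained open, even over fields of characteristic zero.

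Geiss, Leclerc, and Schr\"oer \cite{GLS17} replaced species by algebras $H(C,D,\Omega)$ and $\Pi(C,D)$, which are defined over any field. Fei \cite{Fei26a} identified the convolution algebra of the first with $U(\nplus(C))$. Shi \cite{Shi26} determined when the convolution algebra of the second is the enveloping algebra of a positive part, using a covering quiver. Since primitive functions are supported on indecomposable modules, such realizations produce an indecomposable locally free module for each positive root. However, indecomposable locally free modules can also have rank vectors that are not roots. Species have returned to the subject through Fei's ramified species \cite{Fei26a}, whose Kac theory is the topic of \cite{Fei26b}. In this paper we study hereditary algebras over arbitrary fields directly.

\subsection{Main results}
Let $\Lambda$ be a finite-dimensional hereditary algebra over a field $k$. Our first theorem has no further hypothesis. It therefore covers all hereditary artin algebras, since a connected one has a field as its center.

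\begin{introtheorem}[Theorem~\ref{thm:roots}]\label{intro:roots}
The dimension vector of every indecomposable $\Lambda$-module is a positive root. For each real root there is at most one indecomposable module with that dimension vector, up to isomorphism.
\end{introtheorem}

The converse is proved under one of the following conditions:
\begin{enumerate}
\item[(S1)] $\Lambda/\rad\Lambda$ is a separable $k$-algebra;
\item[(S2)] $\Lambda$ is the tensor algebra of a species, $k$ has characteristic $p>0$, and $[k:k^p]=p$.
\end{enumerate}

\begin{introtheorem}[Theorem~\ref{thm:existence}]\label{intro:existence}
If \textup{(S1)} or \textup{(S2)} holds, then the dimension vectors of indecomposable $\Lambda$-modules are exactly the positive roots. If $k$ has characteristic zero, then each positive imaginary root belongs to infinitely many isomorphism classes.
\end{introtheorem}

Condition (S1) holds for every $\Lambda$ if $k$ is perfect, and for path algebras over any field. Together with (S2), it covers all species over global and local fields. Two questions are left open: existence for the remaining algebras over imperfect fields, and the infinitude of indecomposable modules for imaginary roots over infinite fields of positive characteristic.

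Both theorems rest on one lemma. An indecomposable module over a complete discretely valued field contains a lattice with indecomposable reduction. The proof adapts the successive modifications of lattices used by Thompson \cite{Tho67}, Ribet \cite{Rib76} and Langton \cite{Lan75}. For Theorem~\ref{intro:roots}, we reduce a species along a valuation. Ramification then separates each vertex into several vertices, and we obtain a covering of the kind used in \cite[Section~4]{Shi26}. This lowers the transcendence degree of the ground field and applies to inseparable extensions as well. For Theorem~\ref{intro:existence}, we first extend the method of \cite{CBH98,CB01} to species. The lemma then supplies the divisible roots and the passage to positive characteristic.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation, introduces coverings and states the two theorems. Section~\ref{sec:lattices} contains the results on lattices. Theorem~\ref{thm:roots} is proved in Section~\ref{sec:roots}, and Theorem~\ref{thm:existence} in Section~\ref{sec:existence}.

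\section{Hereditary algebras and root systems}\label{sec:prelim}

Algebras and modules over a field are finite-dimensional, and modules are left modules. For a field extension $K/k$, write $X_K=X\otimes_kK$. Put $E(X)=\End(X)/\rad\End(X)$. We use the Krull--Schmidt and Noether--Deuring theorems freely.

\subsection{Cartan matrices and roots}
Let $\Lambda$ be a hereditary $k$-algebra with simple modules $S_i$, $i\in I$, and put $d_i=\dim_k\End(S_i)$. The dimension vector $[X]\in\Z^I$ records the composition multiplicities of $X$, and $\e_i=[S_i]$. The Euler form is
\[
\langle [X],[Y]\rangle=\dim_k\Hom(X,Y)-\dim_k\Ext^1(X,Y).
\]
Set $(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle$ and $q(\alpha)=\langle\alpha,\alpha\rangle$. The integers $c_{ij}=(\e_i,\e_j)/d_i$ form a generalized Cartan matrix $C$ with symmetrizer $D=\diag(d_i)$. Its Weyl group $W$ is generated by the reflections $s_i(\e_j)=\e_j-c_{ij}\e_i$, and it preserves $q$.

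Let $\mathcal F$ be the set of nonzero $\alpha\in\N^I$ with connected support such that $(\alpha,\e_i)\le0$ for all $i$. The real roots are the vectors $w\e_i$, and the positive imaginary roots are the elements of $W\mathcal F$; see \cite[Chapter~5]{Kac90}. Every root is positive or negative and has connected support. Real roots are indivisible. An integral vector that is a positive rational multiple of a positive imaginary root is again a root.

We use the following results of Kac \cite{Kac80,Kac83}; see also \cite{KR86}. A module is called a brick here if its endomorphisms are the scalars.

\begin{theorem}\label{thm:kac}
Let $k$ be algebraically closed.
\begin{enumerate}
\item The dimension vectors of indecomposable modules are the positive roots. Each positive real root belongs to exactly one isomorphism class.
\item A general module of dimension vector $\gamma\in\mathcal F$ is a direct sum of pairwise Hom-orthogonal bricks whose dimension vectors are rational multiples of $\gamma$.
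\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:divisibility}
Let $X$ be indecomposable with $[X]=n\beta$, where $\beta$ is a positive real root. If $\dim_kE(X)\ge q([X])$, then $n=1$ and $\dim_kE(X)=q(\beta)$.
\end{lemma}

\begin{proof}
Let $Y$ be any module with $[Y]=\beta$. Both $\Hom(Y,X)$ and $\Ext^1(Y,X)$ are modules over the local algebra $\End(X)$. Hence $\dim_kE(X)$ divides $\langle\beta,n\beta\rangle=nq(\beta)>0$. By assumption it is at least $n^2q(\beta)$.
\end{proof}

\subsection{Tensor algebras and species}
Let $R=\prod_{i\in I}R_i$ be a product of nonzero semisimple $k$-algebras. Let $M=\bigoplus M_{ij}$, where $M_{ij}$ is an $(R_i,R_j)$-bimodule on which $k$ acts centrally. We always assume that the quiver with an arrow $j\to i$ for each $M_{ij}\ne0$ has no oriented cycles. Then the tensor algebra $T_R(M)$ is hereditary. Its modules are $R$-modules $X=\bigoplus X_i$ with an $R$-linear map $M\otimes_RX\to X$, and there is an exact sequence
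\begin{multline}\label{eq:standard}
0\to\Hom(X,Y)\to\Hom_R(X,Y)\\
\to\Hom_R(M\otimes_RX,Y)\to\Ext^1(X,Y)\to0 .
\end{multline}
For an $R$-module $X$, define the $R_i$-module
\begin{equation}\label{eq:tilde}
\widetilde X_i=\bigoplus_jM_{ij}\otimes_{R_j}X_j\ \oplus\ \bigoplus_j\Hom_{R_j}(M_{ji},X_j).
\end{equation}

If all $R_i$ are division algebras, we call $T_R(M)$ a \emph{species algebra}. Then $d_i=\dim_kR_i$, and $M_{ij}\oplus M_{ji}$ has dimension $|c_{ji}|$ over $R_j$ for $i\ne j$. Every tensor algebra as above is Morita equivalent to a species algebra. By the Wedderburn--Malcev theorem, so is every hereditary algebra satisfying (S1).

\subsection{Coverings}
Let $\Lambda=T_R(M)$ be a species algebra.

\begin{definition}
A \emph{covering} of $\Lambda$ is a tensor algebra $\Lambda'=T_{R'}(M')$ over a field $k'$, with $R'=\prod_{i\in I}R_i'$, such that $M'_{ij}=0$ whenever $M_{ij}=0$, and
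\begin{equation}\label{eq:covering}
\dim_{k'}\widetilde Y_i=\sum_{j\ne i}|c_{ji}|\dim_{k'}Y_j
\end{equation}
for every $R'$-module $Y$. The \emph{rank} of $Y$ is $\rk Y=(\dim_{k'}Y_i/d_i)_{i\in I}\in\Q^I$.
\end{definition}

Semisimple algebras remain semisimple under separable field extensions, algebraic or not. Thus $\Lambda_K$ is a covering for every separable extension $K/k$, and $\rk X_K=[X]$.

The simple modules of a covering are indexed by $I'=\bigsqcup_iI_i'$, where $I_i'$ indexes the simple $R'_i$-modules. No two vertices of $I_i'$ are adjacent, so their reflections commute. Let $s_i'$ be their product. For a word $w$ in the $s_i$, let $w'$ be the same word in the $s_i'$. Applying \eqref{eq:standard} to simple modules gives
\begin{equation}\label{eq:reflection}
s_i'[Y]=[Y]-2[Y_i]+[\widetilde Y_i].
\end{equation}
Since $d_j|c_{ji}|=d_i|c_{ij}|$, it follows from \eqref{eq:covering} that
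\[
\rk(w'\gamma)=w(\rk\gamma)\qquad(\gamma\in\Z^{I'}).
\]
The next lemma is the usual folding argument for roots; compare \cite{Hub04}.

\begin{lemma}\label{lem:covering}
Let $\gamma$ be a positive root of a covering. Then $\rk\gamma$ is a positive rational multiple of a positive root of $\Lambda$. If it is a positive multiple of $w\e_i$, then $\gamma=w'\e_a$ for some $a\in I_i'$.
\end{lemma}

\begin{proof}
We use induction on the sum of the coordinates of $\rk\gamma$, which ranges over a discrete set. The first assertion is clear if $\gamma$ is simple. Otherwise its connected support is not contained in any $I_i'$, so every $s_i'\gamma$ is a positive root. If $(\rk\gamma,\e_i)>0$ for some $i$, apply the induction hypothesis to $s'_i\gamma$. If there is no such $i$, a multiple of $\rk\gamma$ lies in $\mathcal F$, because its support is connected.

In the second assertion, the rank of the root $(w')^{-1}\gamma$ is a positive multiple of $\e_i$. This root is therefore positive and supported in $I_i'$, so it is simple.
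\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:roots}
Every hereditary algebra over a field $k$ has the following property.
\begin{enumerate}
\item[(K)] If $X$ is indecomposable, then $[X]$ is a positive root. If this root is real, then it determines $X$ among indecomposable modules up to isomorphism, and $\dim_kE(X)=q([X])$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:existence}
Let $\Lambda$ be a hereditary $k$-algebra satisfying \textup{(S1)} or \textup{(S2)}, and let $\alpha$ be a positive root. Then there is an indecomposable module of dimension vector $\alpha$. If $\alpha$ is imaginary and $k$ has characteristic zero, there are infinitely many up to isomorphism.
\end{theorem}

\section{Reduction of indecomposable modules}\label{sec:lattices}

Let $\cO$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $\kappa$. Let $A$ be an $\cO$-algebra, free of finite rank. We fix $z\in A$ and $N\ge1$ with
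\[
zA=Az,\qquad z^N=\pi .
\]
The basic case is $z=\pi$ and $N=1$. Put $A_K=A\otimes_\cO K$ and $\ov A=A/zA$.

A \emph{lattice} in an $A_K$-module $X$ is a finitely generated $A$-submodule $L$ spanning $X$. Its \emph{reduction} is $\ov L=L/zL$. The \emph{twist}
\[
U\longmapsto U(1)=(zA/z^2A)\otimes_{\ov A}U
\]
is a dimension-preserving autoequivalence of the category of $\ov A$-modules, and $U(N)\cong U$. We have $\ov{z^jL}\cong\ov L(j)$, and hence $\dim_KX=N\dim_\kappa\ov L$.

\subsection{Splitting lemma}
For an $\ov A$-module $U$, put
\[
h(U)=\sum_{j=0}^{N-1}\dim_\kappa\Hom(U,U(j)).
\]
Then $h(U\oplus V(1))=h(U\oplus V)$. For an exact sequence $0\to V\to Y\to U\to0$, left exactness of Hom gives $h(Y)\le h(U\oplus V)$ term by term. If the sequence does not split, the inequality for $j=0$ is strict, because $\Hom(U,Y)\to\End(U)$ is not surjective.

Given a decomposition $\ov L=U\oplus V$, we call the preimage $L_1\subseteq L$ of $U$ a \emph{modification} of $L$. Since $zL/zL_1\cong V(1)$, there is an exact sequence
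\begin{equation}\label{eq:modification}
0\longrightarrow V(1)\longrightarrow\ov{L_1}\longrightarrow U\longrightarrow0 .
\end{equation}
Thus $h(\ov{L_1})\le h(\ov L)$, with equality only if \eqref{eq:modification} splits. We call $L$ \emph{minimal} if no finite sequence of modifications lowers $h(\ov L)$. Every lattice can be made minimal by finitely many modifications.

\begin{lemma}\label{lem:splitting}
Let $L$ be minimal and let $\ov L=U\oplus V$. Then $L=L'\oplus L''$, where the $A$-submodules $L'$ and $L''$ have images $U$ and $V$ in $\ov L$.
\end{lemma}

\begin{proof}
Put $L_0=L$, and let $L_1$ be the preimage of $U$. Suppose that $L_n$ has been constructed as a modification of $L_{n-1}$. By minimality the corresponding sequence \eqref{eq:modification} splits, so $zL_{n-1}/zL_n$ has a complement in $\ov{L_n}$. Let $L_{n+1}$ be the preimage of such a complement. For $n\ge1$ we then have
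\[
L_{n+1}+zL_{n-1}=L_n,\qquad L_{n+1}\cap zL_{n-1}=zL_n .
\]
Induction on $n$ gives
\begin{equation}\label{eq:chain}
L_n=L_{n+1}+z^nL,\qquad L_n\cap zL=zL_{n-1}\qquad(n\ge1).
\end{equation}

Set $L'=\bigcap_nL_n$. Given $u_1\in L_1$, the first identity in \eqref{eq:chain} provides $u_n\in L_n$ with $u_{n+1}-u_n\in z^nL$. By completeness these elements converge. The limit lies in $L'$ and is congruent to $u_1$ modulo $zL$. Hence $L'$ has image $U$. The second identity gives $L'\cap zL=zL'$.

Exchanging $U$ and $V$, we obtain $L''$ with image $V$ and $L''\cap zL=zL''$. Nakayama's lemma gives $L=L'+L''$. Finally, $L'\cap L''\subseteq zL$, so $L'\cap L''=z(L'\cap L'')$. Thus $L'\cap L''=0$.
\end{proof}

\begin{corollary}\label{cor:reduction}
Every indecomposable $A_K$-module contains a lattice $L$ with indecomposable reduction. If $N=1$ and a lattice $L_0$ is given, we can choose $L$ so that
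\[
\dim_\kappa\Hom(T,\ov L)\le\dim_\kappa\Hom(T,\ov{L_0})
\]
for every $\ov A$-module $T$.
\end{corollary}

\begin{proof}
Modify $L_0$ until it is minimal, and apply Lemma~\ref{lem:splitting}. The inequality follows from \eqref{eq:modification}.
\end{proof}

\subsection{Lifting isomorphisms}
We now apply the splitting lemma to the graph of an isomorphism.

\begin{proposition}\label{prop:rigidity}
Let $U$ be an indecomposable $\ov A$-module, and put
\[
J=\{j: 0\le j<N,\ U(j)\cong U\}.
\]
Let $\mathcal X$ be a class of indecomposable $A_K$-modules. Assume that every indecomposable reduction of a lattice in $X$ or in $X\oplus Y$, for any $X,Y\in\mathcal X$, is isomorphic to some $U(j)$. Then all $X\in\mathcal X$ are isomorphic, and
\[
\dim_KE(X)\ge|J|\dim_\kappa E(U).
\]
\end{proposition}

\begin{proof}
Let $X,Y\in\mathcal X$. By Corollary~\ref{cor:reduction} and multiplication by powers of $z$, there are lattices $L\subset X$ and $L_1\subset Y$ whose reductions are isomorphic to $U$. For any two such lattices, we claim that every isomorphism $\ov L\to\ov{L_1}$ lifts to an isomorphism $L\to L_1$.

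Choose a lattice $P\subset X\oplus Y$ with $h(\ov P)$ as small as possible. Since $\ov P$ has dimension $2\dim_\kappa U$, it is decomposable. By Lemma~\ref{lem:splitting}, each of its indecomposable summands is the reduction of a lattice in a nonzero proper summand of $X\oplus Y$. Such a summand is isomorphic to $X$ or $Y$. Hence $\ov P\cong U(j)\oplus U(j')$, and $h(\ov P)=h(U\oplus U)$. It follows that $L\oplus L_1$ is minimal.

The graph of an isomorphism $\ov L\to\ov{L_1}$ is a direct summand of $\ov L\oplus\ov{L_1}$. It therefore lifts to a direct summand $L'$ of $L\oplus L_1$. The projections from $L'$ to $L$ and $L_1$ are isomorphisms modulo $z$. By Nakayama's lemma and comparison of ranks, they are isomorphisms. This proves the claim, and in particular $X\cong Y$.

Now take $Y=X$ and $L_1=z^jL$ with $j\in J$. Put $f=\dim_\kappa E(U)$. The space $\Hom(\ov L,\ov{z^jL})\cong\End(U)$ has an $f$-dimensional subspace whose nonzero elements are isomorphisms. Lift a basis of it to maps $\varphi_{j1},\dots,\varphi_{jf}\colon L\to z^jL$. Consider $\varphi=\sum c_{jl}\varphi_{jl}$, where the $c_{jl}\in K$ are not all zero. Let $m$ be the least of the numbers $j+N\operatorname{ord}_\pi(c_{jl})$. It is attained for only one $j$. Hence $\varphi$ maps $L$ into $z^mL$ and induces an isomorphism of reductions, so $\varphi$ is invertible. The $\varphi_{jl}$ are thus linearly independent modulo $\rad\End(X)$.
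\end{proof}

\section{Dimension vectors of indecomposable modules}\label{sec:roots}

We prove Theorem~\ref{thm:roots} by three reductions. Note that (K) is invariant under Morita equivalence.

\subsection{Passage to a species}

\begin{lemma}\label{lem:species}
If all species algebras over $k$ satisfy \textup{(K)}, then so do all hereditary $k$-algebras.
\end{lemma}

\begin{proof}
Let $\Lambda$ be basic and hereditary, with radical $\mathfrak r$. Since $\mathfrak r$ is projective, $\gr\Lambda=\bigoplus\mathfrak r^n/\mathfrak r^{n+1}$ is the species algebra $T_{\Lambda/\mathfrak r}(\mathfrak r/\mathfrak r^2)$. It has the same $C$ and $D$ as $\Lambda$. Put
\[
K=k((t)),\qquad A=\sum_{n\ge0}t^{-n}\mathfrak r^n[[t]]\subset\Lambda_K,\qquad z=t .
\]
Then $A_K=\Lambda_K$ and $\ov A=\gr\Lambda$. The idempotents of $\Lambda$ lie in $A$, so reduction preserves dimension vectors.

If $X$ is an indecomposable $\Lambda$-module, then $E(X_K)=E(X)((t))$ is a division algebra. So $X_K$ is indecomposable, and $[X]$ is a root by Corollary~\ref{cor:reduction}. Fix a real root $\beta$ which occurs, and let $\mathcal X$ consist of the $X_K$ with $X$ indecomposable and $[X]=\beta$. Since $2\beta$ is not a root, (K) for $\gr\Lambda$ verifies the hypothesis of Proposition~\ref{prop:rigidity}. Hence $X$ is unique and $\dim_kE(X)\ge q(\beta)$. Equality follows from Lemma~\ref{lem:divisibility}.
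\end{proof}

\subsection{Separable field extensions}

\begin{lemma}\label{lem:descent}
Let $\Lambda$ be a species algebra over $k$, and let $K/k$ be a separable extension. If $\Lambda_K$ satisfies \textup{(K)}, then so does $\Lambda$.
\end{lemma}

\begin{proof}
Let $X$ be indecomposable. As an $\End(X)$-module, each $X_i$ has a filtration with factors $E(X)$. Thus, for an idempotent $\epsilon\in\End(X)\otimes_kK$, we have $\dim_K\epsilon(X_i)_K=c\dim_kX_i$ with $c$ independent of $i$. In other words, every summand of $X_K$ has rank proportional to $[X]$. By Lemma~\ref{lem:covering}, either $[X]$ is an imaginary root, or $[X]=n\,w\e_i$ with $n\ge1$.

In the second case, Lemma~\ref{lem:covering} and (K) give
\[
X_K\cong\bigoplus_{a\in I_i'}U_a^{\,n_a},
\]
where $U_a$ is the unique indecomposable module with $[U_a]=w'\e_a$, and $n_a=0$ if there is none. The vectors $w'\e_a$ are pairwise orthogonal. Since $E(X)\otimes_kK$ is semisimple, it equals $E(X_K)$. Therefore
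\[
\dim_kE(X)=\sum_an_a^2\dim_KE(U_a)=\sum_an_a^2\,q([U_a])=q([X]).
\]
Lemma~\ref{lem:divisibility} gives $n=1$. The $w'\e_a$ are linearly independent, so $[X]$ determines the $n_a$. It therefore determines $X_K$, and hence $X$.
\end{proof}

\subsection{The covering over the residue field}\label{subsec:residue}
Let $K$, $\cO$, $\pi$ and $\kappa$ be as in Section~\ref{sec:lattices}, and let $\Lambda=T_R(M)$ be a species algebra over $K$. The valuation of $K$ extends uniquely to each division algebra $R_i$; see \cite[Section~12]{Rei75}. Rescale it so that all values on all $R_i$ are integers, and let $N$ be the value of $\pi$.

Let $R^{m}=\prod_iR_i^m$, where $R_i^m$ consists of the elements of value at least $m$. Let $M_0$ be the $\cO$-span of a $K$-basis of $M$, and put
\[
M^m=\sum_{a+b\ge m}R^aM_0R^b .
\]
These are finitely generated $\cO$-modules, with $\pi R^m=R^{m+N}$ and $\pi M^m=M^{m+N}$. Form the spaces of $N\times N$ matrices
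\[
\cR=(R^{a-b})_{0\le a,b<N},\qquad \cM=(M^{a-b})_{0\le a,b<N}.
\]
Then $\cR=\prod_i\cR_i$ is a ring and $\cM$ is an $\cR$-bimodule. Let $z\in\cR$ be the matrix acting on columns by
\[
z(x_0,\dots,x_{N-1})=(x_1,\dots,x_{N-1},\pi x_0).
\]
We have $z^N=\pi$ and
\[
z\cR=\cR z=(R^{a-b+1}),\qquad z\cM=\cM z=(M^{a-b+1}).
\]
Put $A=T_\cR(\cM)$. Then $A_K$ is the algebra of $N\times N$ matrices over $\Lambda$, whose modules are the $X^N$ for $\Lambda$-modules $X$.

\begin{lemma}\label{lem:residue}
The algebra $A$ is free over $\cO$, and $\ov A$ is a covering of $\Lambda$. Moreover:
\begin{enumerate}
\item $\rk\ov L=[X]$ for every lattice $L\subset X^N$;
\item the simple $\ov A$-modules over $i$ are the twists of a single module $S$, which satisfies $\rk S=\e_i$ and $h(S)=d_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equality $\dim_\kappa\ov L_i=\dim_KX_i$ holds for any $R$-module $X$ and any $\cR$-lattice $L\subset X^N$. This gives (1).

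The columns of $\cR_i$ are $z^{-b}P$, $0\le b<N$, where $P=(R_i^a)_{0\le a<N}$. An element of $P\setminus zP$ has, for some $a$, an $a$-th entry of value exactly $a$. Such an element generates $P$. Hence $S=\ov P$ is simple, of dimension $d_i$, and
\[
\ov{\cR_i}\cong\bigoplus_{j=0}^{N-1}S(j).
\]
Thus $\ov{\cR_i}$ is semisimple, and $h(S)=\dim_\kappa\Hom(\ov{\cR_i},S)=d_i$. This proves (2).

Every $\cR$-lattice $L$ is projective. Indeed, there is a map from a direct sum of columns onto $L$ which is bijective modulo $z$. Its kernel $L'$ satisfies $L'=zL'$, because $L$ is torsion-free, and so $L'=0$. Applied to $\cM$ and then to its tensor powers, this shows that $A$ is free over $\cO$. Also $zA=Az$ and $\ov A=T_{\ov\cR}(\ov\cM)$.

It remains to check \eqref{eq:covering}. Every $\ov\cR$-module is the reduction of an $\cR$-lattice $L$ in some $X^N$. Since $z\cM=\cM z$ and $\cM$ is projective, we have
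\[
\ov\cM\otimes_{\ov\cR}\ov L=\ov{\cM\otimes_\cR L},\qquad
\Hom_{\ov\cR}(\ov\cM,\ov L)=\ov{\Hom_\cR(\cM,L)} .
\]
So the module \eqref{eq:tilde} attached to $\ov L$ is the reduction of a lattice in $(\widetilde X_i)^N$. Its dimension is $\dim_K\widetilde X_i=\sum_{j\ne i}|c_{ji}|\dim_\kappa\ov L_j$.
\end{proof}

\begin{example}
Let $K=\C((t))$ and $R_i=\C((t^{1/d_i}))$. Then $\ov A$ is Morita equivalent to the path algebra of a quiver with $N/d_i$ vertices over $i$, and \eqref{eq:covering} is the folding identity in \cite[Lemma~4.2]{Shi26}.

For an inseparable example, take $R_2=K=\mathbb F_2((t))$ and $M=M_{12}=R_1=K(\sqrt t)$, which gives type $B_2$. Over an algebraic closure of $K$, this species algebra becomes the algebra $H(C,D,\Omega)$ of \cite{GLS17}, which is not hereditary. For $N=2$, the algebra $\ov A$ is hereditary of type $A_3$.
\end{example}

\begin{proposition}\label{prop:complete}
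If $\ov A$ satisfies \textup{(K)}, then so does $\Lambda$.
\end{proposition}

\begin{proof}
Let $X$ be indecomposable. Corollary~\ref{cor:reduction} gives an indecomposable $\ov A$-module $U$ of rank $[X]$. By Lemma~\ref{lem:covering}, either $[X]$ is an imaginary root, or $[U]=w'\e_a$ with $a\in I_i'$. In the second case $[X]=w\e_i$ by Lemma~\ref{lem:residue}(2).

Assume that we are in the second case. Twisting permutes each $I_j'$ and preserves the Euler form, so it commutes with $w'$. It is transitive on $I_i'$. By Lemma~\ref{lem:covering} and (K), every indecomposable $\ov A$-module whose rank is a multiple of $w\e_i$ is therefore a twist of $U$. Moreover, $U(j)\cong U$ if and only if $S_a(j)\cong S_a$, and $\dim_\kappa E(U)=\dim_\kappa\End(S_a)$. Hence
\[
|J|\dim_\kappa E(U)=h(S_a)=d_i=q(w\e_i).
\]
Apply Proposition~\ref{prop:rigidity} to all $Y^N$ with $Y$ indecomposable and $[Y]=w\e_i$. It shows that $X$ is unique and $\dim_KE(X)\ge q([X])$. Lemma~\ref{lem:divisibility} gives equality.
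\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
Over any given field, it suffices by Lemma~\ref{lem:species} to consider a species algebra $\Lambda$. If $k$ is perfect, apply Lemma~\ref{lem:descent} to its algebraic closure and use Theorem~\ref{thm:kac}(1). This settles characteristic zero and finite fields.

Next, let $k$ be finitely generated over $\mathbb F_p$, of transcendence degree $e\ge1$. We use induction on $e$. Take the local ring of a prime divisor on a normal variety over $\mathbb F_p$ with function field $k$. It is an excellent discrete valuation ring, so the completion $K$ of $k$ is separable over $k$. Its residue field is finitely generated of transcendence degree $e-1$. The algebra $\Lambda_K$ is Morita equivalent to a species algebra, so it satisfies (K) by induction and Proposition~\ref{prop:complete}. Lemma~\ref{lem:descent} gives (K) for $\Lambda$.

Finally, let $k$ be any field of characteristic $p$. Given indecomposable modules $X$ and $Y$, choose a finitely generated subfield over which $R$, $M$, $X$, $Y$ and $\rad\End(X)$ are defined. Over this subfield we obtain a species algebra with the same $C$ and $D$, and indecomposable forms of $X$ and $Y$. The dimension of $E(X)$ is unchanged. Thus (K) follows from the finitely generated case.
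\end{proof}

\section{Existence of indecomposable modules}\label{sec:existence}

Let $\Lambda=T_R(M)$ be a species algebra over $k$. Until Section~\ref{subsec:positive}, we assume that $k$ has characteristic zero.

\subsection{Deformed preprojective relations}
The two lemmas of this subsection are the versions for species of the lifting theorem of \cite{CB01} and the reflection functors of \cite{CBH98}. We include their proofs.

Let $F/k$ be a field extension, and let $X$ be an $R_F$-module. Put
\[
\g(X)=\End_{R_F}(X),\qquad \Rep(X)=\Hom_{R_F}(M\otimes_RX,X).
\]
Let $G(X)$ be the algebraic group of units of $\g(X)$. For $\xi\in\g(X)$ and $x\in\Rep(X)$, write $\xi\cdot x=\xi x-x(1\otimes\xi)$. By \eqref{eq:standard}, we have $\dim\g(X)-\dim\Rep(X)=q([X])$, where $q$ is the quadratic form of $\Lambda_F$.

For $\lambda\in\Q^I$, put $\tr_\lambda(\xi)=\sum_i\lambda_i\tr_F(\xi|X_i)/d_i$. A \emph{$\lambda$-pair} on $X$ is an element $(x,x^*)\in\Rep(X)\times\Rep(X)^*$ such that
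\begin{equation}\label{eq:pair}
x^*(\xi\cdot x)=\tr_\lambda(\xi)\qquad(\xi\in\g(X)).
\end{equation}
Isomorphisms of pairs are induced by isomorphisms of $R_F$-modules. For a quiver, $\lambda$-pairs are the modules over a deformed preprojective algebra.

\begin{lemma}\label{lem:trace}
A module $x\in\Rep(X)$ extends to a $\lambda$-pair if and only if $\tr_\lambda$ vanishes on $\End(x)$. In this case $\lambda\cdot\rk U=0$ for every direct summand $U$ of $x$. Over an algebraically closed field, the $\lambda$-pairs lying over the orbit of such an $x$ form a variety of dimension $\dim\Rep(X)$.
\end{lemma}

\begin{proof}
The kernel of $\xi\mapsto\xi\cdot x$ is $\End(x)$, which proves the first assertion. For the second, take $\xi$ to be a projection onto $U$. If the map $\xi\mapsto\xi\cdot x$ has rank $m$, then the orbit has dimension $m$ and the solutions of \eqref{eq:pair} form an affine space of dimension $\dim\Rep(X)-m$.
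\end{proof}

We let $W$ act on the parameters $\lambda$ by $(w\lambda)\cdot(w\alpha)=\lambda\cdot\alpha$. Thus $(s_i\lambda)_j=\lambda_j-c_{ij}\lambda_i$.

\begin{lemma}\label{lem:reflect}
Suppose that $\lambda_i\ne0$. There is an equivalence between the groupoids of $\lambda$-pairs and of $s_i\lambda$-pairs which acts on dimension vectors by $s_i'$ and commutes with field extensions. It carries an algebraic family over an open subset of an affine space to an algebraic family over a dense open subset.
\end{lemma}

\begin{proof}
Write $\widetilde X_i=P\oplus Q$ for the two parts of \eqref{eq:tilde}. A module structure consists of maps $a\colon P\to X_i$ and $b\colon X_i\to Q$, and of a part $x_0$ not involving $i$. Put $\tr=\tr_F/d_i$. In characteristic zero the trace pairing is perfect. We can therefore write $x^*=(a^*,b^*,x_0^*)$, where $a^*\colon X_i\to P$ and $b^*\colon Q\to X_i$ are $(R_i)_F$-linear. Define
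\[
\iota=(a^*,b)\colon X_i\to\widetilde X_i,\qquad
\rho=(a,-b^*)\colon\widetilde X_i\to X_i,\qquad \Theta=\iota\rho .
\]
For $\xi$ supported at $i$, equation \eqref{eq:pair} says that $\rho\iota=\lambda_i$. For $\xi$ vanishing at $i$, it says that
\begin{equation}\label{eq:away}
x_0^*(\xi\cdot x_0)-\tr(\Theta\tilde\xi)=\tr_\lambda(\xi),
\end{equation}
where $\tilde\xi$ is the induced endomorphism of $\widetilde X_i$.

Since $\lambda_i\neq0$, the map $\iota$ identifies $X_i$ with the image of $\Theta$. A $\lambda$-pair is thus equivalent to the data $(X_j)_{j\ne i}$, $x_0$, $x_0^*$ and $\Theta$, subject to \eqref{eq:away} and $\Theta^2=\lambda_i\Theta$. Replace $\Theta$ by $\Theta-\lambda_i$. Since
\[
\tr(\tilde\xi)=\sum_{j\ne i}|c_{ij}|\tr_F(\xi|X_j)/d_j ,
\]
the new data satisfy the same conditions for $s_i\lambda$. This operation is invertible. The new space at $i$ is a complement to $X_i$ in $\widetilde X_i$, so \eqref{eq:reflection} gives the dimension vector.

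In a family, the new space is the image of the idempotent $1-\Theta/\lambda_i$. Near a rational point, this idempotent identifies the image at that point with the nearby images. This proves the last assertion.
\end{proof}

\subsection{Indivisible roots}

\begin{lemma}\label{lem:fundamental}
Let $\beta_0\in\mathcal F$ be indivisible. There are a finite extension $F/k$ and a $\Lambda_F$-brick $X$ such that $[F:k]\rk X=\beta_0$ and $q([X])\le0$.
\end{lemma}

\begin{proof}
Let $\bar k$ be an algebraic closure, and let $\gamma$ be the dimension vector for $\Lambda_{\bar k}$ obtained from $\beta_0$ by extension of scalars. The group $\Gal(\bar k/k)$ fixes $\gamma$ and is transitive on each $I_i'$. Hence $(\gamma,\e_a)$ has the same sign as $(\beta_0,\e_i)$ for $a\in I_i'$. So the restriction of $\gamma$ to each connected component of its support lies in the fundamental set of $\Lambda_{\bar k}$. By \eqref{eq:covering}, each component maps onto the support of $\beta_0$. The components are therefore Galois conjugate, and all these restrictions have rank proportional to $\beta_0$.

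The $k$-points of an affine space are dense. By Theorem~\ref{thm:kac}(2), there is a $\Lambda$-module $X$ with $[X]=\beta_0$ such that $X_{\bar k}$ is a sum of Hom-orthogonal bricks $B$, each having $q([B])\le0$ and rank proportional to $\beta_0$. Since $\beta_0$ is indivisible, $X$ is indecomposable. Its endomorphism algebra $F$ is commutative and reduced, so it is a field. Regard $X$ as a $\Lambda_F$-module. Then $X\otimes_F\bar k$ is one of the bricks $B$, and the assertions follow.
\end{proof}

\begin{proposition}\label{prop:indivisible}
Let $\beta$ be an indivisible positive root. If $\beta$ is real, it is the dimension vector of an indecomposable module. If $\beta$ is imaginary, there are a nonempty open subset $Z$ of an affine space over $k$ and an algebraic family $(Y_u)_{u\in Z}$ of modules of dimension vector $\beta$ such that:
\begin{enumerate}
\item $Y_u$ is indecomposable for every $u\in Z\bigl(k((t))\bigr)$;
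\item over an algebraically closed extension of $k$, no isomorphism class occurs on a dense subset of $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose positive roots $\beta_j=s_{i_j}\beta_{j-1}$, $1\le j\le m$, such that $\beta_m=\beta$ and $\beta_0$ is simple or lies in $\mathcal F$. Then $\beta_{j-1}$ is not proportional to $\e_{i_j}$. Choose $\lambda^0\in\Q^I$ general subject to $\lambda^0\cdot\beta_0=0$, and put $\lambda^j=s_{i_j}\lambda^{j-1}$. We may assume that $\lambda^{j-1}_{i_j}\ne0$ for all $j$, and that
\begin{equation}\label{eq:generic}
\lambda^m\cdot\alpha\ne0\quad\text{for all $\alpha\in\N^I\setminus\{0,\beta\}$ with $\beta-\alpha\in\N^I$.}
\end{equation}
Lemma~\ref{lem:reflect} converts $\lambda^0$-pairs into $\lambda^m$-pairs.

If $\beta_0$ is simple, the corresponding simple module extends to a $\lambda^0$-pair. We obtain a $\lambda^m$-pair of dimension vector $\beta$. Its underlying module is indecomposable by Lemma~\ref{lem:trace} and \eqref{eq:generic}.

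Now let $\beta_0\in\mathcal F$. Take $F$ and $X$ from Lemma~\ref{lem:fundamental}, and put $\mu=1-q([X])\ge1$. Over the open set of bricks in $\Rep(X)$, the $\lambda^0$-pairs form an affine bundle of rank $\mu$. Its total space has dimension $\dim\Rep(X)+\mu$, and the $G(X)$-orbits in it have dimension $\dim\Rep(X)-\mu$. Choose a dense open subset $Z'$ of the total space which is open in an affine space over $F$. After shrinking $Z'$, we obtain a family of $\lambda^m$-pairs $(y_u,y_u^*)_{u\in Z'}$ on an $R_F$-module $Y$. These pairs have only scalar automorphisms, and each isomorphism class of pairs has codimension at least $2\mu$ in $Z'$. Also $q([Y])=1-\mu$.

Suppose that, over some algebraically closed field, the $y_u$ lie in one orbit for all $u$ in a dense open set $Z''$. By Lemma~\ref{lem:trace}, the map
\[
G(Y)\times Z''\to\Rep(Y)\times\Rep(Y)^*,\qquad (g,u)\mapsto g(y_u,y_u^*),
\]
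has image of dimension at most $\dim\Rep(Y)$. Its fibers have dimension at most $1+\dim Z''-2\mu$. Hence
\[
1-\mu=\dim G(Y)-\dim\Rep(Y)\le1-2\mu,
\]
a contradiction.

Shrink $Z'$ further so that $Z'=Z_F$, where $Z$ is open in an affine space over $k$. Push the family forward along the finite map $Z_F\to Z$, and call the result $(Y_u)$. Its dimension vector is $[F:k]\rk Y=\beta$. At a geometric point, $Y_u$ is the direct sum of the fibers at $u$ of the conjugates of the family $y$. This gives (2). By Lemma~\ref{lem:trace}, every summand of a geometric fiber has rank orthogonal to $\lambda^m$. The algebras $R_i((t))$ are division algebras, so ranks over $k((t))$ are integral. Now (1) follows from \eqref{eq:generic}.
\end{proof}

\subsection{Multiples of imaginary roots}
The trace condition cannot distinguish proportional dimension vectors. We treat their case by restriction of scalars followed by reduction.

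\begin{proposition}\label{prop:multiples}
Let $\beta$ be an indivisible positive imaginary root, and let $n\ge1$. There are infinitely many pairwise nonisomorphic indecomposable modules of dimension vector $n\beta$.
\end{proposition}

\begin{proof}
Take $(Y_u)_{u\in Z}$ from Proposition~\ref{prop:indivisible}. Put $K=k((t))$ and $K'=k((s))$, where $s^n=t$. Let $\Omega$ be an algebraic closure of $K'$. Recall that the indecomposable summands over $\Omega$ of an indecomposable module over $K$ or $K'$ are Galois conjugate, up to isomorphism.

\smallskip\noindent\textbf{Step 1: general pairs of fibers.}
We claim that $Y_u$ and $Y_{u'}$ have no common indecomposable summand for general $(u,u')\in Z(\Omega)^2$. This condition is constructible. If the claim fails, some indecomposable module is a summand of $Y_u$ for general $u$. The set $\mathcal U$ of isomorphism classes of such modules is finite and stable under $\Gal(\Omega/K)$. For general $u\in Z(K)$, the module $Y_u$ is indecomposable and has a summand over $\Omega$ in $\mathcal U$. So all its indecomposable summands over $\Omega$ lie in $\mathcal U$. Thus only finitely many isomorphism classes occur on a dense set, contrary to Proposition~\ref{prop:indivisible}(2).

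Let $e$ and $f$ be the general values of $\dim\End(Y_u)$ and $\dim\Hom(Y_u,Y_{u'})$. Then $e>f$. Otherwise these Hom spaces would form a vector bundle near a general point of the diagonal. The identity would extend to a family of isomorphisms, again contradicting Proposition~\ref{prop:indivisible}(2).

\smallskip\noindent\textbf{Step 2: construction.}
Fix $u_0\in Z(k)$ and consider
\[
u(s)=u_0+u_1s+\dots+u_ns^n\in Z(k[[s]]),
\]
where the $u_j$ have coordinates in $k$. The matrix $\bigl((\zeta s)^j\bigr)$, with $\zeta^n=1$ and $1\le j\le n$, is invertible. So the tuples $(u(\zeta s))_\zeta$ are dense in $Z(\Omega)^n$. By Step~1 we can choose $u(s)$ so that no two of the modules $Y_{u(\zeta s)}$ have a common summand over $\Omega$.

Let $X$ be the indecomposable $\Lambda_{K'}$-module $Y_{u(s)}$, regarded as a $\Lambda_K$-module. Then
\[
X_\Omega\cong\bigoplus_{\zeta^n=1}Y_{u(\zeta s)},\qquad
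X\otimes_KK'\cong Y_{u(s)}\oplus Y',
\]
where $Y'$ and $Y_{u(s)}$ have no common summand over $\Omega$. The group $\Gal(\Omega/K)$ permutes the terms of the first sum transitively. Therefore, for any nonzero summand $X_1$ of $X$, the module $X_1\otimes_KK'$ has $Y_{u(s)}$ as a summand. Since $Y_{u(s)}$ occurs only once in $X\otimes_KK'$, the module $X$ is indecomposable.

The family gives a $\Lambda[[t]]$-lattice $L_0\subset X$ whose reduction has a filtration with $n$ factors $Y_{u_0}$. Apply Corollary~\ref{cor:reduction} to $L_0$, with $z=t$. We obtain a lattice $L$ whose reduction $V(u_0)$ is an indecomposable $\Lambda$-module of dimension vector $n\beta$.

\smallskip\noindent\textbf{Step 3: distinguishing the modules.}
The reduction of $\Hom(L_0,L)$ embeds in $\Hom(\ov{L_0},\ov L)$. By semicontinuity and Step~1,
\[
n\dim_k\Hom(Y_{u_0},V(u_0))\ge\dim_K\End(X)\ge ne+n(n-1)f>n^2f .
\]
On the other hand, if $u_0'\in Z(k)$ satisfies $\dim\Hom(Y_{u_0},Y_{u_0'})=f$, then Corollary~\ref{cor:reduction} gives
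\[
\dim_k\Hom(Y_{u_0},V(u_0'))\le nf .
\]
Thus $V(u_0)\not\cong V(u_0')$. Since $k$ is infinite, we can choose successively infinitely many points of $Z(k)$ such that each pair satisfies this open condition.
\end{proof}

\subsection{Positive characteristic}\label{subsec:positive}

\begin{lemma}\label{lem:lift}
Let $\Lambda=T_R(M)$ be a species algebra over a field $k$ of characteristic $p>0$, satisfying \textup{(S1)} or \textup{(S2)}. There are a complete discrete valuation ring $\cO$ of characteristic zero with residue field $k$, and an $\cO$-algebra $A$, free of finite rank, such that $A/\pi A\cong\Lambda$ and $A_K$ is a species algebra with the same $C$ and $D$.
\end{lemma}

\begin{proof}
Let $F_i$ be the center of $R_i$, and let $F_i^0/k$ be its maximal separable subextension. There are $c\in k^\times$ and powers $r_i$ of $p$ such that
\[
F_i=F_i^0[y_i]/(y_i^{r_i}-c).
\]
Under (S1), take all $r_i=1$. Under (S2), take any $c\notin k^p$; it is a $p$-basis of each $F_i^0$.

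Let $\cO$ be a Cohen ring of $k$ with all $r_i$-th roots of unity adjoined, and lift $c$ to $\tilde c\in\cO$. Let $\cO_i^0$ be the finite \'etale $\cO$-algebra lifting $F_i^0$, and put $\cO_i=\cO_i^0[y_i]/(y_i^{r_i}-\tilde c)$. Over a complete local ring, every central simple algebra over the residue field lifts to an Azumaya algebra \cite{Az51}. So $R_i$ lifts to an Azumaya $\cO_i$-algebra $\cR_i$. Each nonzero element of $\cR_i$ is a unit times a power of $\pi$. Hence $\cR_i\otimes_\cO K$ is a division algebra, and finitely generated $\cO$-free $\cR_i$-modules are free.

It remains to lift each $M_{ij}$ to an $\cO$-free module over $B=\cR_i\otimes_\cO\cR_j^{\mathrm{op}}$. We treat the case $r_i\ge r_j=r$; the other is symmetric. Put $y=y_j/y_i^{r_i/r}$. Then $B$ is an Azumaya algebra over
\[
\cO_i\otimes_\cO\cO_j=(\cO_i\otimes_\cO\cO_j^0)[y]/(y^r-1).
\]
In particular, it is projective over $\cO[y]/(y^r-1)$. Since $F_i\otimes_kF_j^0$ is a product of fields, the radical of $B/\pi B$ is generated by the central element $y-1$. Thus $B/\pi B$ is a Nakayama algebra, and each of its indecomposable modules is a summand of $B/(\pi,(y-1)^m)$ for some $m\le r$. Choose a monic divisor $g\in\cO[y]$ of $y^r-1$ of degree $m$. The algebra $B/gB$ is free over $\cO$ and lifts $B/(\pi,(y-1)^m)$. Since idempotents lift, so do all the summands.

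We obtain a lift $\cM$ of $M$, and $A=T_{\prod\cR_i}(\cM)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
We may assume that $\Lambda$ is a species algebra. In characteristic zero, the assertions follow from Propositions~\ref{prop:indivisible} and~\ref{prop:multiples}. In characteristic $p$, take $A$ from Lemma~\ref{lem:lift}. By the first case, $A_K$ has an indecomposable module of dimension vector $\alpha$. Corollary~\ref{cor:reduction}, with $z=\pi$, gives an indecomposable $\Lambda$-module with the same dimension vector.
\end{proof}

\end{document}
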